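# ℵ₁-categoricity in $L_{\omega_1,\omega}$ is absolute

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that every $\aleph_1$-categorical complete sentence of $L_{\omega_1,\omega}$ is $\omega$-stable. It follows that the Baldwin–Lachlan characterization of $\aleph_1$-categoricity holds for complete sentences, and that $\aleph_1$-categoricity of an arbitrary sentence of $L_{\omega_1,\omega}$ is absolute. We also construct an $\aleph_1$-categorical sentence with no model of size $\aleph_3$. Thus Shelah's theorem that such a sentence has a model of size $\aleph_2$ is optimal.

## 1. Introduction

Vocabularies are countable, and categoricity in $\kappa$ includes the existence of a model of size $\kappa$. After a definitional expansion, the models of a complete sentence of $L_{\omega_1,\omega}$ are the atomic models of a complete first-order theory [B09, Ch. 6]. Such a class is called an *atomic class*.

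For an atomic model $M$, let $S_{at}(M)$ be the set of types $\operatorname{tp}(\bar a/M)$ of finite tuples such that $M\bar a$ is atomic. The class is *$\omega$-stable* if $S_{at}(M)$ is countable for countable $M$. A *Vaughtian pair* consists of countable atomic models $M\precneqq N$ and a formula $\varphi(x)$ over $M$ with $\varphi(M)=\varphi(N)$, although $\varphi$ gains solutions in some other atomic elementary extension of $M$.

### Previous results

A first-order theory is $\aleph_1$-categorical if and only if it is $\omega$-stable and has no Vaughtian pair [BL71]. In particular, first-order $\aleph_1$-categoricity is absolute. Whether the same holds for $L_{\omega_1,\omega}$ is a long-standing problem; see [B12, BLS24, BLS25]. The following was known.

* Shelah proved that an $\aleph_1$-categorical atomic class is $\omega$-stable and has amalgamation for countable models, first assuming $\diamondsuit$ [Sh75] and then assuming $2^{\aleph_0}<2^{\aleph_1}$ [Sh83].
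* In [Sh07, §3] he proved in ZFC that $\aleph_1$-categoricity gives a model of size $\aleph_2$. In [Sh07, §6] he showed that under $\mathrm{MA}_{\aleph_1}$ amalgamation can fail for an $\aleph_1$-categorical sentence using the quantifier $Q$, "there are uncountably many". The $L_{\omega_1,\omega}$ variant proposed there turned out not to be categorical; see [BLS24, §1].
* Weak consequences of $\omega$-stability were derived in ZFC in [BLS16, LS19, BLS25].
* Categoricity in $\aleph_1$ is absolute for atomic classes that are $\omega$-stable or have arbitrarily large models [B12].
* The strongest ZFC result is due to Baldwin, Laskowski and Shelah [BLS24]: an $\aleph_1$-categorical atomic class *with a model of size $(2^{\aleph_0})^+$* is $\omega$-stable. They ask whether every $\aleph_1$-categorical atomic class has arbitrarily large models.

The eventual categoricity theorem announced in [O26] concerns sufficiently large cardinals and is not used here.

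### New results

All results are theorems of ZFC.

**Theorem A.** *An atomic class with an uncountable model is $\aleph_1$-categorical if and only if it is $\omega$-stable and has no Vaughtian pair.*

The new implication is that categoricity gives $\omega$-stability. Since $\omega$-stability gives amalgamation for countable models [B09, Ch. 19], no $L_{\omega_1,\omega}$ example of the kind proposed in [Sh07, §6] exists. Theorem A also shows that $\aleph_1$-categoricity is preserved by naming finitely many constants. This answers the $L_{\omega_1,\omega}$ case of a question at the end of [Sh07, §3].

**Theorem B.** *Let $\mathcal V$ be a transitive model of ZFC, and let $\psi$ be a sentence of $L_{\omega_1,\omega}$ in the sense of $\mathcal V$, not necessarily complete. Then $\mathcal V$ satisfies "$\psi$ is $\aleph_1$-categorical" if and only if $\psi$ is $\aleph_1$-categorical. In particular, forcing cannot change $\aleph_1$-categoricity.*

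**Theorem C.** *For every $n\ge1$ there is a complete sentence of $L_{\omega_1,\omega}$ that is categorical in $\aleph_0,\dots,\aleph_n$, has a model of size $\aleph_{n+1}$, and has no larger model.*

Theorem C answers the question from [BLS24] negatively. It also shows that the extra hypothesis of [BLS24] is not automatic when CH fails. We do not decide whether, in ZFC, having fewer than $2^{\aleph_1}$ models of size $\aleph_1$ already implies $\omega$-stability.

### Method

We study *points*, which are finite tuples of dimension one. The main idea is to build two models along the same $(\omega,1)$-morass. At each stage where two ordinals split, the first model commits itself to finitely many possibilities for the points attached to them (Proposition 5.1). Categoricity prevents the second model from avoiding these possibilities, and this gives a substitute for compactness (Proposition 6.3). We use it to find two independent points with the same type over a model. A further construction then shows that stationary types are dense.

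Pseudo-closure and our finite conditions come from [BLS16], and §4 is close to the rank and domination theory of [BLS25]. Duplicating one point at a time is an idea from [BL19]. We prove everything we need about these notions. Theorem C combines torsors, in the spirit of [HS90], with Mitchell's theorem on derived limits.

## 2. Pseudo-closure and conditions

In §§2–7, $T$ is a complete theory with an uncountable atomic model. "Model" means atomic model of $T$, and $\mathfrak M$ is the countable model.

We use the following standard facts freely. All models are $\omega$-homogeneous and realize the same types of finite tuples, so finite configurations can be copied between models. Finite elementary maps between countable models extend to isomorphisms. Every countable atomic set embeds in $\mathfrak M$.

The letters $A,B,C,R,V,W$ denote finite sets, enumerated when necessary. They lie in $\mathfrak M$ unless the context says otherwise. Juxtaposition denotes union.

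Put
$$\operatorname{pcl}(B)=\bigcap\{M\preceq\mathfrak M: B\subseteq M\}.$$
Whether $z\in\operatorname{pcl}(B)$ depends only on $\operatorname{tp}(zB)$, so the notation makes sense in every model. For infinite $X$, let $\operatorname{pcl}(X)$ be the union of the closures of its finite subsets. This is a closure operator, and elementary submodels are closed. As there is an uncountable model, $\operatorname{pcl}(B)\ne\mathfrak M$.

A *filtered model* is a model $N$ of size $\aleph_1$ with a continuous increasing chain $(N_\gamma)_{\gamma<\omega_1}$ of countable sets whose union is $N$. An isomorphism between the underlying models of two filtered models matches their filtrations on a club.

**Lemma 2.1.** *Let $B\subseteq M\precneqq M^+$, with $M^+$ countable. There is a filtered model with $(N_{\gamma+1},N_\gamma)\cong_B(M^+,M)$ for all $\gamma$. Hence, if the class is $\aleph_1$-categorical, then for every filtered model $N$ there are $\gamma$ and an elementary embedding $M^+\to N$ taking $M$ onto $N_\gamma$.*

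*Proof.* Start with $M$. At successor steps use $N_\gamma\cong_B M$, and at limits take unions. ∎

A *condition* $p$ is a chain $A_0\subseteq\dots\subseteq A_n$ together with *heads*
$$d_t\in A_t\setminus\operatorname{pcl}(A_{t-1})\qquad(1\le t\le n).$$
We call $A_0$ the *base* and $1,\dots,n$ the *levels*. A set $X$ is *admissible at $A_s$* if $d_t\notin\operatorname{pcl}(A_{t-1}X)$ for all $t>s$. A finite admissible set $C$ can be *added at $A_s$*: replace $A_t$ by $A_tC$ for all $t\ge s$. The result is again a condition.

**Lemma 2.2.** *For all $p$, $s$ and $C$, some $C'\equiv_{A_s}C$ is admissible at $A_s$.*

*Proof.* Put $M_n=\mathfrak M$. Going downwards, choose $M_{t-1}\prec M_t$ containing $A_{t-1}$ and omitting $d_t$. Take $C'$ inside $M_s$. ∎

**Lemma 2.3.** *Let $d\notin\operatorname{pcl}(B)$ and $\mathbb P=\{W\supseteq B:d\notin\operatorname{pcl}(W)\}$. There is $M\prec\mathfrak M$ containing $B$ such that $d\notin M$ and $d\in\operatorname{pcl}(Mz)$ for every $z\in\mathfrak M\setminus M$.*

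*Given $F:\mathbb P\to\mathbb P$ with $F(W)\supseteq W$, we can also arrange that $F(W)\subseteq M$ for cofinally many finite $W\subseteq M$.*

*Proof.* Build an increasing sequence in $\mathbb P$ by dovetailing three kinds of steps. Add Tarski–Vaught witnesses, using Lemma 2.2. Add the next element of $\mathfrak M$ if the result is in $\mathbb P$. Apply $F$. Let $M$ be the union. ∎

## 3. Building models along a morass

Velleman [V84] proved in ZFC that a neat simplified $(\omega,1)$-morass exists. We fix one, in the following form.

**Fact 3.1.** *There are integers $0\le\eta_k<\theta_k$, with $\theta_0=1$ and $\theta_{k+1}=2\theta_k-\eta_k$, and sets $\mathcal F_k$ of increasing maps $\theta_k\to\omega_1$, with the properties below. Let $\sigma_k^0:\theta_k\to\theta_{k+1}$ be the inclusion. Let $\sigma^1_k$ fix each $i<\eta_k$ and send $\eta_k+j$ to $\theta_k+j$. Call composites of these maps, including identities, transitions.*

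1. *$\mathcal F_k=\{g\sigma_k^\epsilon:g\in\mathcal F_{k+1},\ \epsilon<2\}$.*
2. *$\mathcal F=\bigcup_k\mathcal F_k$ is directed, where $f\le g$ means that $f=g\pi$ for a transition $\pi$.*
3. *The ranges of the members of $\mathcal F$ cover $\omega_1$.*

A *$\theta$-graded condition* is a condition $p$ with a nondecreasing map from its levels onto $\theta$. For $i\le\theta$, let $p[i]$ be $A_t$ for the last level $t$ of grade less than $i$, with $p[0]=A_0$. Thus $p[\theta]=A_n$.

Let $\pi:\theta\to\theta'$ be increasing. An *embedding $p\to p'$ over $\pi$* is an elementary map $e:p[\theta]\to p'[\theta']$ with $e(A_0)\subseteq A_0'$, together with an increasing map $t\mapsto t'$ of levels that acts on grades by $\pi$ and satisfies
$$e(d_t)=d'_{t'},\qquad e(A_t)\subseteq A'_{t'}.$$
If $e$ is an inclusion and $\pi$ is the identity, then $p'$ *extends* $p$.

A *construction* is a sequence of $\theta_k$-graded conditions $p_k$, with embeddings $e^\epsilon_k:p_k\to p_{k+1}$ over $\sigma^\epsilon_k$, such that $e^0_k$ and $e^1_k$ agree on $p_k[\eta_k]$.

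We also require $p_{k+1}$ to contain witnesses for all satisfiable instances of the first $k$ formulas with parameters from the images of $p_k$. This is always arranged by enlarging the top set at the end of the step. Doing so changes no $p_{k+1}[i]$ with $i<\theta_{k+1}$, and we do not mention it again. Unless specified, $p_0$ is any condition with one level.

**Stacking.** Suppose that $\theta_k$-graded conditions $p^0,p^1$ coincide up to $R=p^0[\eta_k]=p^1[\eta_k]$. Suppose also that $p^0[\theta_k]$ is admissible for $p^1$ at $R$. By Lemma 2.2, this can always be achieved by moving $p^0$ with an automorphism over $R$.

The *stack* consists of $p^0$ followed by the levels of $p^1$ above $R$, each enlarged by $p^0[\theta_k]$. It is a $\theta_{k+1}$-graded condition into which $p^\epsilon$ embeds over $\sigma_k^\epsilon$.

**Lemma 3.2.** *A construction determines a filtered model $N$ and elementary maps $\hat f:p_k[\theta_k]\to N$, for $f\in\mathcal F_k$, with the following properties.*

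1. *$\widehat{g\sigma_k^\epsilon}=\hat g e_k^\epsilon$.*
2. *For $f,g\in\mathcal F_k$, the maps $\hat f,\hat g$ agree on $p_k[0]$. If $f(i)=g(j)$, then $i=j$ and they agree on $p_k[i+1]$.*
3. *$N_\gamma$ is the directed union of the sets $\hat f(p_k[i])$ with $f\in\mathcal F_k$ and $f(i)=\gamma$.*
4. *If $f(i)=\gamma$, then $\hat f(p_k[i+1])\subseteq N_{\gamma+1}$, and $N_\gamma$ is admissible for $\hat f(p_k)$ at $\hat f(p_k[i])$.*

*Proof.* A factorization of a transition $\pi:\theta_k\to\theta_l$ gives an embedding $\hat\pi:p_k\to p_l$. All these embeddings agree on $p_k[0]$. We show by induction on $l$ that if $\pi(i)=\rho(j)$, then $i=j$ and $\hat\pi,\hat\rho$ agree on $p_k[i+1]$.

Write $\pi=\sigma^\epsilon_{l-1}\pi_0$ and $\rho=\sigma^{\epsilon'}_{l-1}\rho_0$. If $\epsilon=\epsilon'$, apply the induction hypothesis. Otherwise $\pi_0(i)=\rho_0(j)<\eta_{l-1}$. The induction hypothesis applies again, and the common image of $p_k[i+1]$ lies in $p_{l-1}[\eta_{l-1}]$, where $e^0_{l-1}$ and $e^1_{l-1}$ agree.

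Taking $i=\theta_k-1$ shows that $\hat\pi$ does not depend on the factorization. Let $N$ be the direct limit over $\mathcal F$ of the resulting system of finite elementary maps. It is an atomic set, and by the witness requirement it is a model. Clauses 1 and 2 follow, using directedness.

Define $N_\gamma$ as the directed union of the sets $\hat f(p_k[i_f])$, where $i_f$ is the number of values of $f$ below $\gamma$. These sets form a continuous chain with union $N$, and they are countable by clause 2. Clause 3 and the first part of clause 4 are immediate.

Let $f(i)=\gamma$ and let $W\subseteq N_\gamma$ be finite. Write $f=g\pi$ with $W\subseteq\hat g(p_l[\pi(i)])$. A level $t$ of $p_k$ of grade at least $i$ goes to a level of $p_l$ whose preceding set contains both $\hat\pi(A_{t-1})$ and $p_l[\pi(i)]$. This proves admissibility. In particular $N_\gamma\neq N$, so $|N|=\aleph_1$. ∎

**Remark 3.3.** Three of our constructions have the following simple form. At step $k$, stack two copies of $p_k$. Then make finitely many successive extensions, one for each $i<\theta_{k+1}$ and each tuple of a specified kind in the stack.

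Let $\gamma<\omega_1$, and let a finite tuple of the resulting model be given. By Lemma 3.2, we can identify some $p_{k+1}$ with its image under a map $\hat g$ so that $g(i)=\gamma$ and the tuple lies in the stack $p$, with its entries from $N_\gamma$ in $p[i]$. For every condition $p$ arising from then on during that step, $p[i]\subseteq N_\gamma$ and $N_\gamma$ is admissible at $p[i]$.

Finally, for each $k$ the ranges of the members of $\mathcal F_k$ cover $\omega_1$, by Fact 3.1(1) and (3). Let $\gamma(k)$ be the unique $i$ such that $f(i)=\gamma$ for some $f\in\mathcal F_k$. For $\gamma\ne\delta$, put
$$\Delta(\gamma,\delta)=\max\{k:\gamma(k)=\delta(k)\}.$$
The maximum exists by directedness and because $\theta_0=1$. The function $\Delta$ depends only on the morass.

## 4. Points

**From here through §7.1, the class is $\aleph_1$-categorical.**

**Lemma 4.1.** *There is no Vaughtian pair. Consequently, if $B\subseteq A$, $x\notin\operatorname{pcl}(B)$ and $d\notin\operatorname{pcl}(A)$, then there are $W\supseteq A$ and $x'\equiv_Bx$ with $d\in\operatorname{pcl}(Wx')\setminus\operatorname{pcl}(W)$.*

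*Proof.* Call a formula *large* if it has a solution outside the pseudo-closure of its parameters. A formula over a countable model is large exactly when it gains solutions in some elementary extension that is a model.

By bookkeeping along an $\omega_1$-chain, there is a model of size $\aleph_1$ in which every large formula has uncountably many solutions. By Lemma 2.1, a Vaughtian pair would give a model of size $\aleph_1$ in which some large formula has only countably many. This contradicts categoricity.

For the second assertion, take $M$ from Lemma 2.3 for $A$ and $d$. The formula isolating $\operatorname{tp}(x/B)$ is large, so it has a solution $x'\in\mathfrak M\setminus M$. Then $d\in\operatorname{pcl}(Mx')$. ∎

**Definition 4.2.** A *point over $B$* is a finite tuple $a$ with a distinguished entry $d\notin\operatorname{pcl}(B)$, its *head*, such that for all $W\supseteq B$ and all $z$,
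$$z\in\operatorname{pcl}(Wa)\setminus\operatorname{pcl}(W)\ \Longrightarrow\ d\in\operatorname{pcl}(Wz).$$
It is *generic over* $X\supseteq B$ if $d\notin\operatorname{pcl}(X)$. If it is generic over $W\supseteq B$, then both $a$ and $Wa$ are points over $W$.

**Lemma 4.3.** *If $d$ is an entry of $a$ and $d\notin\operatorname{pcl}(B)$, then $a$ is a point with head $d$ over some $W\supseteq B$.*

*Proof.* Suppose not, and let $\mathbb P$ be as in Lemma 2.3. Then every member of $\mathbb P$ is contained in some $W$ for which there is $z\in\operatorname{pcl}(Wa)\setminus\operatorname{pcl}(W)$ with $Wz\in\mathbb P$. So Lemma 2.3 gives $M$ such that:

* (i) $d\notin M$, and $d\in\operatorname{pcl}(Mz)$ for every $z\in\operatorname{pcl}(Ma)\setminus M$;
* (ii) for cofinally many finite $W\subseteq M$, the set $\operatorname{pcl}(Wa)\setminus\operatorname{pcl}(W)$ meets $M$.

By Lemma 2.1, every filtered model has some $a,d,\gamma$ satisfying (i) and (ii) with $M=N_\gamma$. We construct one that does not.

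Follow Remark 3.3. For each $i$, each subset $a$ of the stack and each $d\in a$, modify the current condition $p$ as follows.

* If $d$ is admissible at $p[i]$, add it there.
* Otherwise, look for $W\supseteq p[i]$ and $z\in\operatorname{pcl}(Wa)\setminus\operatorname{pcl}(W)$ with $Wz$ admissible at $p[i]$. If they exist, add $W$ at $p[i]$. Then insert $Wz$, with head $z$, as the first level of grade $i$, and add $z$ to all later sets.

Suppose that $a,d,\gamma$ satisfy (i) and (ii) in the resulting model. Consider a moment when they were treated, as in Remark 3.3. Since $d\notin N_\gamma$, the first case did not occur. Hence $d_t\in\operatorname{pcl}(A_{t-1}d)$ for some level $t$ above $p[i]$.

By (ii) and the admissibility of $N_\gamma$, suitable $W,z$ existed. For the chosen $z$ we have
$$z\in\operatorname{pcl}(N_\gamma a)\setminus N_\gamma,\qquad d_t\notin\operatorname{pcl}(A_{t-1}N_\gamma z).$$
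The second statement gives $d\notin\operatorname{pcl}(N_\gamma z)$, contradicting (i). ∎

Let $\phi$ be the type of a point over $B_0$. Call its realizations *$\phi$-points*, and let $D$ be the set of their heads. For $d\in D$ and $W\supseteq B_0$, Definition 4.2 gives *exchange*:
$$z\in\operatorname{pcl}(Wd)\setminus\operatorname{pcl}(W)\ \Longrightarrow\ d\in\operatorname{pcl}(Wz).$$
So pseudo-closure over $W$ is a pregeometry on $D$. A sequence of $\phi$-points is *independent* over a set if its sequence of heads is.

**Lemma 4.4.** *Let $W\supseteq B_0$. Suppose that each $a_t$, for $1\le t\le n$, is a point over a subset of $Wa_{<t}$. Suppose that the heads $d_t$ lie in $D$ and are independent over $W$. Then*
$$D\cap\operatorname{pcl}(Wa_1\dots a_n)=D\cap\operatorname{pcl}(Wd_1\dots d_n).$$
*In particular, $d_t\notin\operatorname{pcl}(Wa_{<t})$ for each $t$.*

*Proof.* Induct on $n$, for all $W$. Put $V=Wa_{<n}$. By induction, $d_n\notin\operatorname{pcl}(V)$. Let $z\in D\cap\operatorname{pcl}(Va_n)$. If $z\notin\operatorname{pcl}(V)$, then $d_n\in\operatorname{pcl}(Vz)$, and exchange gives $z\in\operatorname{pcl}(Vd_n)$. So in either case $z\in\operatorname{pcl}(Wd_na_{<n})$. Apply the induction hypothesis over $Wd_n$. ∎

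A condition is *prepared for $\phi$ at $A_s$* if $B_0\subseteq A_s$ and, for each $t>s$:

* $A_t$ is a point over $A_{t-1}$ with head $d_t$;
* some $x_t\in A_t\cap D$ satisfies $\operatorname{pcl}(A_{t-1}x_t)=\operatorname{pcl}(A_{t-1}d_t)$.

Then $A_t$ is also a point with head $x_t$. Adding an admissible set at $A_s$ preserves preparedness.

**Lemma 4.5.** *Given finitely many types of points over subsets of $A_s$, a condition can be prepared for all of them at $A_s$ by enlarging the sets $A_t$ with $t\ge s$.*

*Proof.* Treat $t=n,n-1,\dots,s+1$ in this order. Apply Lemma 4.1 once for each given type, and then Lemma 4.3. This gives $W\supseteq A_{t-1}$ and a tuple $\bar x$, with one entry from each relevant set $D$, such that $A_t\bar x$ is a point over $W$ with head $d_t$, and $d_t\in\operatorname{pcl}(Wx)$ for each entry $x$. By exchange, $x\in\operatorname{pcl}(Wd_t)$.

By Lemma 2.2, we may move $W\bar x$ over $A_t$ to make it admissible at $A_t$. Add $W$ at $A_{t-1}$ and $\bar x$ at $A_t$. The levels already treated keep their properties. ∎

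The next lemma lets us copy information about independent points into a low part of a condition.

**Lemma 4.6.** *Let $p$ be prepared for $\phi$ at $R=A_s$. Let $\bar b$ be a sequence of $\phi$-points in $p$ that is independent over $W\supseteq R$. Then some $W'\equiv_{R\bar b}W$ is admissible at $R$.*

*Proof.* The sequence $\bar x=(x_t)_{t>s}$ is independent over $R$. By Lemma 4.4, the heads $\bar y$ of $\bar b$ lie in $\operatorname{pcl}(R\bar x)$. Choose $\bar z\subseteq\bar x$ so that $\bar y\bar z$ is a basis, over $R$, of the span of $\bar x$.

Lemma 4.4, applied to $\bar b$ over $Rz_{<j}$, gives $z_j\notin\operatorname{pcl}(R\bar bz_{<j})$. So Lemma 2.2 gives $W'\equiv_{R\bar b}W$ with $z_j\notin\operatorname{pcl}(W'\bar bz_{<j})$ for all $j$. Hence $\bar y\bar z$ is independent over $W'$.

The sequence $\bar x$ has the same length and span, so it too is independent over $W'$. By Lemma 4.4, $x_t\notin\operatorname{pcl}(W'A_{t-1})$, and therefore $d_t\notin\operatorname{pcl}(W'A_{t-1})$, for all $t>s$. ∎

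## 5. Comparing models along the morass

Fix the type $\phi$ of a point over $B_0$. A *generic type* over $W\supseteq B_0$ is the type over $W$ of a $\phi$-point generic over $W$. By Lemma 2.2, it has a generic extension over every larger finite set.

A *box* over $W$ is a pair of generic types over $W$. A *refinement* of it is a box over some $W'\supseteq W$ extending it in both coordinates. For $b,c$ generic over $W$, write
$$\operatorname{box}(b,c/W)=(\operatorname{tp}(b/W),\operatorname{tp}(c/W)).$$

Let $B\supseteq B_0$. A family $\mathcal D$ of boxes over supersets of $B$ is *dense open over $B$* if it is invariant under $\operatorname{Aut}(\mathfrak M/B)$, is closed under refinement, and contains a refinement of every box over a superset of $B$.

**Proposition 5.1.** *Let $\mathcal D$ be dense open over $B$. There are finite sets $\mathcal D_k\subseteq\mathcal D$, for $k<\omega$, with the following property.*

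*Let $N$ be any filtered model with $B\subseteq N_0$. For each $\gamma<\omega_1$, let $b_\gamma$ and $c_\gamma$ be $\phi$-points of $N$, each generic over $N_\gamma$. Then there are $\gamma\ne\delta$ and a finite $W$, with $B\subseteq W\subseteq N_\gamma\cap N_\delta$, such that $\operatorname{box}(b_\gamma,c_\delta/W)$ is isomorphic over $B$ to a member of $\mathcal D_{\Delta(\gamma,\delta)}$.*

*Proof.* We first define a construction. At step $k$, a *task* is a tuple $(i,B',b,c)$ in which $i\le\eta_k$, the tuple $B'\subseteq p_k[i]$ has the same type as $B$, and $b,c$ are tuples of $p_k$ realizing the corresponding copy of $\phi$. There are finitely many tasks. When treating a task, we use the copies of $\phi$ and $\mathcal D$ determined by $B'$.

*Phase 1.* Prepare $p_k$ at $p_k[\eta_k]$ for all these copies of $\phi$. Let $p^0=p^1$ be the result, and let $e^\epsilon:p_k\to p^\epsilon$ be the inclusions. We modify these data, keeping $p^0$ and $p^1$ equal up to $R=p^0[\eta_k]=p^1[\eta_k]$ and prepared at $R$.

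Consider the tasks in turn. If $e^0b$ and $e^1c$ are each generic over the current $R$, choose a refinement $(\psi_0,\psi_1)\in\mathcal D$ of their box over $R$, say over $W$. Apply automorphisms over $R$ separately to $p^0$ and $p^1$, composing them with $e^0$ and $e^1$, so that
$$e^0b\models\psi_0,\qquad e^1c\models\psi_1.$$
By Lemma 4.6, applied to a single point on each side, we can also make $W$ admissible at $R$ for both conditions. Add $W$ to both. After the last task, stack $p^0$ and $p^1$, and call the result $p$.

*Phase 2.* Consider the tasks again. For the task $(i,B',b,c)$, first prepare $p$ at $p[i]$. Suppose that $(e^0b,e^1c)$ is then independent over $p[\eta_k]$. The task was then acted on in Phase 1, so the box of this pair over $p[\eta_k]$ is in $\mathcal D$. Lemma 4.6 gives a copy of $p[\eta_k]$ over $p[i]\,e^0b\,e^1c$ that is admissible at $p[i]$. Add this copy at $p[i]$.

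Let $p_{k+1}$ be the final condition, with embeddings $e^0_k,e^1_k$. For every task we have arranged:

> (†) If $(e_k^0b,e_k^1c)$ is independent over $p_{k+1}[\eta_k]$, then its box over $p_{k+1}[i]$ is in $\mathcal D$.

Let $\mathcal D_k$ consist of the finitely many boxes arising in (†), each transported by an automorphism taking $B'$ to $B$. Let $N^*$ be the filtered model given by the construction.

*Verification.* Let $N,b_\gamma,c_\gamma$ be given. By categoricity, identify $N$ with $N^*$. The two filtrations agree on a club $E$. Fix $\alpha\in E$.

For each $\gamma\in E$ above $\alpha$, choose $n$ and $f_\gamma\in\mathcal F_n$ such that
$$\alpha,\gamma\in\operatorname{ran}f_\gamma,\qquad b_\gamma c_\gamma\subseteq\operatorname{ran}\hat f_\gamma,\qquad B\subseteq\hat f_\gamma(p_n[\alpha(n)]).$$
These properties persist when $f_\gamma$ is replaced by a larger member of $\mathcal F$.

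There are $\gamma\ne\delta$ with the same $n$ and with $\gamma(n)=\delta(n)$. Put $k=\Delta(\gamma,\delta)\ge n$. We may assume that $f_\gamma,f_\delta\in\mathcal F_k$. We have $\gamma(k)=\delta(k)$ and $\gamma(k+1)\ne\delta(k+1)$. So, interchanging $\gamma$ and $\delta$ if necessary, there are $g,g'\in\mathcal F_{k+1}$ with
$$f_\gamma=g\sigma^0_k,\qquad f_\delta=g'\sigma^1_k,\qquad \gamma(k+1)\ge\eta_k,\qquad\delta(k+1)\ge\theta_k.$$

Put $i=\alpha(k)$. Then $\sigma_k^0(i)=\alpha(k+1)=\sigma^1_k(i)$, so $i<\eta_k$ and $g(i)=g'(i)=\alpha$. By Lemma 3.2, $\hat g$ and $\hat g'$ agree on $p_{k+1}[i]$. Let $W$ be the common image, so that $B\subseteq W\subseteq N_\alpha$.

Let $B'=\hat f_\gamma^{-1}(B)=\hat f_\delta^{-1}(B)$, $b=\hat f_\gamma^{-1}(b_\gamma)$ and $c=\hat f_\delta^{-1}(c_\delta)$. Then $(i,B',b,c)$ is a task.

Since $b_\gamma$ is generic over $N_\gamma$, the point $e^0_kb$ is generic over $p_{k+1}[\eta_k]$. Since $c_\delta$ is generic over $N_\delta$, the point $e^1_kc$ is generic over $p_{k+1}[\theta_k]$, which contains $e^0_kb$. So (†) applies.

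Finally, $b_\gamma=\hat g(e^0_kb)$ and $c_\delta=\hat g'(e^1_kc)$. Hence the common restriction of $\hat g$ and $\hat g'$ to $p_{k+1}[i]$ carries the box in (†) to $\operatorname{box}(b_\gamma,c_\delta/W)$. ∎

## 6. Colours

A *colour over $B\supseteq B_0$* is the type over $B$ of a pair of $\phi$-points independent over $B$. In the following definitions, boxes and generic types are over supersets of $B$.

* A colour $q$ *occurs* in a box over $W$ if some realization of $q$, independent over $W$, has that box.
* It is *dense* in a box if it occurs in every refinement.
* A set $Q$ of colours is *recurrent on* a generic type $\psi$ if, for every generic extension $\psi'$ of $\psi$, some member of $Q$ occurs in $(\psi',\psi')$. A colour $q$ is recurrent if $\{q\}$ is.

A colour that occurs in a refinement of a box occurs in the box. By Lemma 2.2, some colour occurs in every box. So the set of all colours is recurrent on every generic type.

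A condition is *marked* if $B\subseteq A_0$ and each $d_t$ is the head of a specified $\phi$-point $a_t\subseteq A_t$.

**Lemma 6.1.** *Let $p$ be marked and prepared at $R=A_s$. Let $Q$ be recurrent on each $\operatorname{tp}(a_t/B)$. There is an automorphism $x\mapsto x'$ over $R$ such that $A_n$ is admissible for $p'$ at $R$ and, for $t,u>s$,*
$$\operatorname{tp}(a_ta_t'/B)\in Q,\qquad a_ta'_u\equiv_Ra_ta_u\quad(t\ne u).$$

*Proof.* Choose $a_t'$ for $t=s+1,\dots,n$, keeping all the points $a_u$ with $u>s$, together with the points $a'_u$ already chosen, independent over $R$.

At step $t$, let $W$ consist of $R$ and all these points except $a_t$. By Lemma 4.4, $a_t$ is generic over $W$. Recurrence gives $a_t'\equiv_Wa_t$ such that $(a_t,a_t')$ is independent over $W$ and has colour in $Q$.

Replacing any set of the $a_t$ by the corresponding $a_t'$ preserves the type of $(a_{s+1},\dots,a_n)$ over $R$. To see this, undo the replacement with the largest index and use induction. This gives the displayed equivalences and an automorphism over $R$ taking each $a_t$ to $a_t'$.

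Admissibility follows from Lemma 4.4 applied to $A_{s+1},\dots,A_n,A'_{s+1},\dots,A'_n$. ∎

By a *$Q$-step* we mean the following: prepare a marked $\theta_k$-graded condition $p$ at $p[\eta_k]$, and stack it with the copy given by Lemma 6.1. The result is again marked.

**Proposition 6.2.** *Every colour is dense in some box.*

*Proof.* Let $q=\operatorname{tp}(bc/B)$ be a counterexample. The family $\mathcal D$ of boxes in which $q$ does not occur is then dense open over $B$.

By Lemma 4.4, $B\subseteq Bb\subseteq Bbc$ is a marked condition. Give both levels grade $0$, and run a construction by $Q$-steps, where $Q$ is the set of all colours. Each grade $i$ of $p_k$ carries two marked points $b_i,c_i$. By Lemma 6.1 and induction, $(b_i,c_j)$ has colour $q$ for all $i,j$.

By Lemma 3.2, the resulting model has points $b_\gamma,c_\gamma\subseteq N_{\gamma+1}$, generic over $N_\gamma$, such that every pair $(b_\gamma,c_\delta)$ has colour $q$. If $\gamma\ne\delta$, this pair is independent over $N_\gamma\cap N_\delta$. So $q$ occurs in the box supplied by Proposition 5.1, a contradiction. ∎

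**Proposition 6.3.** *Let $\psi$ be a generic type over $B$, and let $Q$ be a set of colours over $B$ that is recurrent on $\psi$. Then a single $q\in Q$ is recurrent on some generic extension of $\psi$.*

*Proof.* Suppose not. A colour is recurrent exactly when its converse is, so we may assume that $Q$ is closed under converses.

Let $\mathcal D$ consist of the boxes in which either no member of $Q$ occurs or some member of $Q$ is dense. This family is invariant and closed under refinement.

To see that it is dense, suppose that $q\in Q$ occurs in a box over $W$, as witnessed by $(b,c)$. By Proposition 6.2, the colour $\operatorname{tp}(bc/W)$ is dense in some box. That box refines the given one, and $q$ is dense in it.

Take the sets $\mathcal D_k$ from Proposition 5.1. Choose finite $Q_k\subseteq Q$ so that, in each box of $\mathcal D_k$, either no member of $Q$ occurs or a member of $Q_k$ is dense.

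We now run a construction with one marked point $a_j\models\psi$ in each grade $j$, starting from $B\subseteq Ba_0$. At step $k$, first prepare the condition at its base $R$.

Then consider in turn each $j<\theta_k$ and $q\in Q_k$. The colour $q$ is not recurrent on $\operatorname{tp}(a_j/R)$. So there is $W\supseteq R$, with $a_j$ generic over $W$, such that $q$ does not occur in $\operatorname{box}(a_j,a_j/W)$. By Lemma 4.6, we can add such a $W$ to the base. After all these additions, the base $V_k$ satisfies:

> (‡) For each $j<\theta_k$, no member of $Q_k$ occurs in $\operatorname{box}(a_j,a_j/V_k)$.

Finish step $k$ with a $Q$-step. By induction, any two distinct marked points have colour in $Q$.

The resulting model has points $a_\gamma\subseteq N_{\gamma+1}$, generic over $N_\gamma$, any two of which have colour in $Q$. Apply Proposition 5.1 with $b_\gamma=c_\gamma=a_\gamma$ to obtain $\gamma,\delta,W$, and put $k=\Delta(\gamma,\delta)$.

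A member of $Q$ occurs in $\operatorname{box}(a_\gamma,a_\delta/W)$, so some $q\in Q_k$ is dense in it. Let $V\subseteq N_0$ be the image of $V_k$. Then $q$ occurs in $\operatorname{box}(a_\gamma,a_\delta/WV)$, and hence in $\operatorname{box}(a_\gamma,a_\delta/V)$. But this last box is a copy of $\operatorname{box}(a_j,a_j/V_k)$, where $j=\gamma(k)=\delta(k)$. This contradicts (‡). ∎

## 7. Proof of Theorem A

### 7.1. Categoricity implies $\omega$-stability

The type of a point over $W$ is *stationary* if it has only one generic extension over each finite superset of $W$.

**Proposition 7.1.** *The type $\phi$ of any point has a stationary generic extension.*

*Proof.* We first find two independent $\phi$-points with the same type over a model.

We construct increasing finite sets $W_n$ with union $\mathfrak M$, increasing generic types $\psi_n$ over $W_n$, and increasing colours $q_n$ over $W_n$, such that $q_n$ is recurrent on $\psi_{n+1}$. Begin with $W_0=B_0$ and $\psi_0=\phi$.

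At step $n$, let $Q$ be the set of colours over $W_n$ extending $q_{n-1}$, or all colours if $n=0$. It is recurrent on $\psi_n$. Proposition 6.3 gives $q_n$ and $\psi_{n+1}$. Extend $\psi_{n+1}$ generically so that $W_{n+1}$ contains the $n$th element of $\mathfrak M$.

If $(b,c)$ realizes $\bigcup_nq_n$, then $\mathfrak Mbc$ is a countable atomic set. It is therefore contained in a countable model. The points $b,c$ are independent over $\mathfrak M$ and have the same type over $\mathfrak M$. Lemma 2.1 now gives:

> (∗) In every filtered model there are $\gamma$, a copy of $B_0$ in $N_\gamma$, and two realizations of the corresponding copy of $\phi$ that are independent over $N_\gamma$ and have the same type over $N_\gamma$.

Suppose that $\phi$ has no stationary generic extension.

*Claim.* If $\phi$-points $b,c$ are independent over $R\supseteq B_0$, then they are independent and have different types over some $W\supseteq R$.

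By Proposition 6.2, $\operatorname{tp}(bc/R)$ is dense in some box. The first coordinate of that box is not stationary, so the box has a refinement with two different coordinates. The colour $\operatorname{tp}(bc/R)$ occurs in this refinement, and homogeneity proves the claim.

Now run a construction as in Remark 3.3. Treat each $i$, each copy of $B_0$ in the set $p[i]$ of the stack, and each pair $b,c$ of corresponding points in the stack. First prepare the current condition at $p[i]$. If $b,c$ are then independent over $p[i]$, use the claim and Lemma 4.6 to add at $p[i]$ a set over which their types differ.

By Remark 3.3, the resulting model violates (∗). ∎

The second step of this proof, placing a countable atomic set inside a model, has no analogue for Shelah's $L(Q)$ example.

We can now prove $\omega$-stability. Call a condition *stationary above $A_s$* if, for each $t>s$, the set $A_t$ is a point with head $d_t$ whose type over $A_{t-1}$ is stationary. By Proposition 7.1, the proof of Lemma 4.5 can achieve this: at level $t$, enlarge $W$ further before applying Lemma 2.2. Stationarity of the levels already treated is preserved.

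Suppose that $p$ is stationary above $R$, and that $X\supseteq R$ is admissible at $R$. Then the type of $p$ over $R$ determines its type over $X$. Indeed, fix a finite $W$ with $R\subseteq W\subseteq X$. For each successive level $t$ above $R$, the type of $A_t$ over $WA_{t-1}$ is the unique generic extension of its type over $A_{t-1}$.

Run a construction as in Remark 3.3, making the current condition stationary above $p[i]$ for each $i$ in turn. In the resulting model $N$, the type of any finite tuple over any $N_\gamma$ is determined by the following data:

* a finite set $R\subseteq N_\gamma$;
* the type over $R$ of a finite condition that is stationary above $R$;
* the position of the tuple in that condition.

Let $r\in S_{at}(\mathfrak M)$. It is realized in a proper countable elementary extension of $\mathfrak M$ that is a model. By Lemma 2.1, an isomorphism of $\mathfrak M$ onto some $N_\gamma$ takes $r$ to a type realized in $N$. So $r$ is determined by data of the same kind over a finite subset of $\mathfrak M$. There are only countably many such data.

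Thus the class is $\omega$-stable. By Lemma 4.1 it has no Vaughtian pair.

### 7.2. The converse

This direction is known (see [B12]). We include the Baldwin–Lachlan argument for completeness. Assume that the class is $\omega$-stable and has no Vaughtian pair.

The atomic $1$-types over $\mathfrak M$ form a countable $G_\delta$ subset of the Stone space. The unrealized ones form a nonempty relatively closed subset, which has an isolated point by Baire's theorem. So some formula $\varphi(x,\bar m)$ belongs to exactly one unrealized atomic type over $\mathfrak M$. The same then holds over every countable model containing $\bar m$.

If $M$ is a countable model and $Ma$ is atomic, the types that keep $Ma$ atomic form a countable dense $G_\delta$ subset of each Stone space over $Ma$. Hence isolated types are dense. So there is a prime model over $Ma$, unique up to isomorphism over $Ma$.

Let $N,N'$ have size $\aleph_1$, and enumerate them in order type $\omega_1$. Build a continuous $\omega_1$-chain of isomorphisms between countable elementary submodels, starting with one that matches copies of $\bar m$.

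At a successor step, take the first unused solutions of $\varphi$ in $N$ and in $N'$. They exist because there is no Vaughtian pair, and their types correspond. Extend the isomorphism to prime models over them.

The union is an isomorphism between elementary submodels that contain all solutions of $\varphi$. If either submodel were proper, Löwenheim–Skolem would give a Vaughtian pair. Hence $N\cong N'$. This proves Theorem A. ∎

## 8. Proof of Theorem B

For an atomic class, each of the following is a $\Sigma^1_1$ property of the theory.

* There is an uncountable model. This is equivalent to the existence of countable models $M\precneqq M^+$.
* There is a Vaughtian pair.
* The class is not $\omega$-stable. By the perfect set theorem, this says that there are an enumerated countable atomic model and a full binary tree of consistent formulas over it of the following kind. Children imply their parent, siblings are contradictory, and a formula of height $n$ isolates a type over the first $n$ elements of the model.

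By Theorem A and Mostowski's absoluteness theorem, $\aleph_1$-categoricity of an atomic class is absolute for transitive models of ZFC. The translation of a Scott sentence into an atomic class is also absolute. This proves Theorem B for Scott sentences.

For an arbitrary sentence $\psi$ we use three classical results.

1. Satisfiability in $L_{\omega_1,\omega}(Q)$ is absolute for transitive models of ZFC. This follows from Keisler's completeness theorem [K70].
2. If a model of $\psi$ realizes uncountably many types in some countable fragment, then $\psi$ has $2^{\aleph_1}$ models of size $\aleph_1$ [K70].
3. If an uncountable model of $\psi$ realizes only countably many types in each countable fragment, then the Scott sentence of some countable model of $\psi$ has an uncountable model ([Sh75]; see [B09, Ch. 6]).

Suppose that in $\mathcal V$ the sentence $\psi$ has no uncountable model, or has a model as in (2). By (1), the same is true in the universe. Then $\psi$ is $\aleph_1$-categorical in neither.

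Otherwise, (3) gives in $\mathcal V$ a Scott sentence $\psi'$ that implies $\psi$ and has an uncountable model. Both properties are absolute. In either universe, $\psi$ is $\aleph_1$-categorical if and only if $\psi'$ is $\aleph_1$-categorical and $\psi\wedge\neg\psi'$ has no uncountable model. These two statements are absolute. ∎

## 9. Proof of Theorem C

Let $I$ be an infinite set. We consider inverse systems of $\mathbb F_2$-vector spaces indexed by the directed set $[I]^{<\omega}$, whose cofinality is $|I|$. Let $\underline{\mathbb F}_2$ be the constant system, so that $\lim^j=\operatorname{Ext}^j(\underline{\mathbb F}_2,-)$.

**Fact 9.1** (Mitchell [M73]; the upper bound is due to Goblot [G70]). *A directed set of cofinality $\aleph_m$, with $m<\omega$, has cohomological dimension exactly $m+1$ over every nonzero ring. In particular, if $|I|=\aleph_m$, then $\underline{\mathbb F}_2$ has projective dimension $m+1$.*

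A *$j$-chain* is a sequence $\sigma=(\sigma_0\subseteq\dots\subseteq\sigma_j)$ of finite subsets of $I$. Its face $\partial_i\sigma$ omits the $i$th entry, and $\partial\sigma=\sum_i\partial_i\sigma$.

Let $C_j(u)$ be the vector space whose basis is the set of $j$-chains with $u\subseteq\sigma_0$. With the inclusions as structure maps, $C_j$ is an inverse system. It is projective because
$$\operatorname{Hom}(C_j,A)=\prod_\sigma A(\sigma_0).$$
The augmented complex $C_\bullet\to\underline{\mathbb F}_2$ is exact, since at $u$ it is contracted by prefixing $u$ to a chain. So it is a projective resolution.

Fix $n\ge 1$, and put
$$Z=\partial C_{n+3}=\ker(\partial:C_{n+2}\to C_{n+1}).$$
A *retraction* is a morphism $r:C_{n+2}\to Z$ with $r\partial=\partial$. For $|I|=\aleph_m$, Fact 9.1 gives two conclusions.

**(a) A retraction exists if and only if $m\le n+1$.** A retraction exists exactly when $C_{n+2}/Z$ is projective. This holds exactly when $\underline{\mathbb F}_2$ has projective dimension at most $n+2$.

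**(b) If $m\le n$, any two retractions differ by $s\partial$ for some morphism $s:C_{n+1}\to Z$.** Their difference is a cocycle, and $\operatorname{Ext}^{n+2}(\underline{\mathbb F}_2,Z)=0$.

We now describe structures that record a retraction only up to the changes in (b). Such a structure has three parts.

1. An infinite set $I$ of urelements, with the hereditarily finite sets over $I$ and the membership relation. This part codes all chains and all the spaces $Z(u)$.
2. For each $(n+1)$-chain $\sigma$, a nonempty set $X_\sigma$ with a simply transitive action of $Z(\sigma_0)$. These sets partition a second sort, and the projection sending $X_\sigma$ to $\sigma$ is part of the structure.
3. A value $H(\tau,y)\in Z(\tau_0)$ for each $(n+2)$-chain $\tau$ and each choice $y$ of elements $y_\sigma\in X_\sigma$ for the faces $\sigma$ of $\tau$.

We impose two axioms. First, for all choices $s(\sigma)\in Z(\sigma_0)$,
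$$H(\tau,y+s)=H(\tau,y)+\sum_i s(\partial_i\tau).\tag{1}$$
Second, for each $(n+3)$-chain $\rho$ and each choice $y$ on the faces of its faces,
$$\sum_iH(\partial_i\rho,y)=\partial\rho.\tag{2}$$

These structures are the models of a sentence $\psi_n$ of $L_{\omega_1,\omega}$. For the first part, say that membership is extensional on sets, that the empty set and adjunctions exist, and that every object is built from finitely many urelements by a finite term. All the finite combinatorics above is then uniformly definable by countable disjunctions. The projection, the actions and $H$ are relations of fixed finite arity. Every model has size $|I|$.

Given a model, choose $y_\sigma\in X_\sigma$ for every $\sigma$, and put $r(\tau)=H(\tau,y)$. By (2), $r$ is a retraction. By (1), replacing $y$ by $y+s$ replaces $r$ by $r+s\partial$. If two models over $I$ give the same $r$ for choices $y$ and $y'$, then $y_\sigma+z\mapsto y'_\sigma+z$ defines an isomorphism.

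Conversely, a retraction $r$ gives a model: take $X_\sigma$ to be a copy of $Z(\sigma_0)$, and put
$$H(\tau,y)=r(\tau)+\sum_i y_{\partial_i\tau}.$$
Axiom (2) holds because $r\partial=\partial$ and $\partial\partial=0$.

By (a), $\psi_n$ has models of sizes $\aleph_0,\dots,\aleph_{n+1}$ and none of size $\aleph_{n+2}$. By Löwenheim–Skolem it has no larger model. By (b), it is categorical in $\aleph_0,\dots,\aleph_n$. Being $\aleph_0$-categorical with no finite models, it is complete. ∎
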